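\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eqdef}{\overset{\mbox{\tiny{def}}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rth}{{\mathbb{R}^3}}
\newcommand{\sph}{{\mathbb{S}^2}}
\newcommand{\vo}{v_{\text{\o}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Large data solutions for fermions]{Global well-posedness with large data for the relativistic and Newtonian Boltzmann equations for fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

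\begin{abstract}
We prove that the spatially inhomogeneous Boltzmann equation for fermions in three dimensions has a unique global solution for all sufficiently decaying initial data that obey the Pauli principle. Smooth data give smooth solutions. No smallness or symmetry is assumed, and the kernel is not truncated at large momenta. The result covers total cross sections of size $O(g^{-2})$ in the relative momentum $g$. This class contains the relativistic kernels with bounded scattering amplitude, the weak coupling Uehling--Uhlenbeck equation and the unitary Fermi gas. It also covers cutoff soft interactions $g^{-b}$ up to the energy critical exponent: $b>5/3$ in the relativistic case and $b>4/3$ in the Newtonian case. For classical particles and bosons we show that a solution continues as long as it is bounded. The proof rests on a Lorentz invariant bound for the number of collisions, which we derive from the endpoint multilinear Kakeya inequality.
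\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Boltzmann equation was adapted to quantum statistics by Nordheim \cite{No} and by Uehling and Uhlenbeck \cite{UU}, and to special relativity by Lichnerowicz and Marrot \cite{LM}. See \cite{dG} for the relativistic quantum theory. All of these models can be written as
\begin{equation}\label{BE}
\partial_tF+\hat p\cdot\nabla_xF=Q(F),\qquad F(0,x,p)=F_0(x,p),
\end{equation}
with the collision operator
\begin{multline}\label{Q}
Q(F)=\int_\rth dq\int_\sph d\omega\ \vo\,\sigma(g,\theta)
\Big[F'F'_*(1+\tau F)(1+\tau F_*)\\-FF_*(1+\tau F')(1+\tau F'_*)\Big].
\end{multline}
Here $F,F_*,F',F'_*$ are the values at the momenta $p,q,p',q'$, and $\sigma$ is the differential cross section. The parameter $\tau$ is $-1$ for fermions, $0$ for classical particles and $1$ for bosons. For fermions the Pauli principle requires $0\le F\le1$.

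\subsection{Motivation}
Most of the theory of unique global solutions to \eqref{BE} in three space dimensions is perturbative. For relativistic classical particles near equilibrium it was developed by Glassey and Strauss \cite{GS} for hard interactions and by Strain \cite{St} for soft ones. Jang and Strain \cite{JS1} found the asymptotics of the frequency multiplier of the linearized operator without angular cutoff, and used them to extend this theory to singular kernels \cite{JS2}. The larger question behind these works is whether solutions remain regular and unique when the data are far from equilibrium.

For fermions the amplitude of $F$ cannot grow. Dolbeault \cite{Do} used this to prove global well-posedness in the Newtonian case when $\vo\sigma$ is integrable in $(q,\omega)$. If $\sigma\approx g^{-b}$ at infinity, this means $b>4$. The usual quantum mechanical cross sections decay no faster than $g^{-2}$. For them the Pauli principle does not bound the collision frequency, and a singularity could form by the concentration of very energetic particles in a very small region. In this paper we prove that this does not happen.

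\subsection{Notations}
We treat two cases together, with all physical constants equal to one. In the \emph{relativistic case} (R) we put
\[
p^0=e(p)\eqdef\sqrt{1+|p|^2},\quad g(p,q)\eqdef\sqrt{2(p^0q^0-p\cdot q-1)},\quad s\eqdef g^2+4,\quad \iota\eqdef1,
\]
and the spatial domain $\Omega$ is $\rth$ or $\mathbb T^3$. In the \emph{Newtonian case} (N) we put
\[
p^0\eqdef1,\quad e(p)\eqdef1+\tfrac12|p|^2,\quad g(p,q)\eqdef|p-q|,\quad s\eqdef4,\quad\iota\eqdef0,
\]
and $\Omega=\rth$. In both cases $e\ge1$ is the energy of a particle, and
\[
p^\mu\eqdef(p^0,p)\in\R^4,\qquad\hat p\eqdef\frac p{p^0},\qquad d\nu(p)\eqdef\frac{dp}{p^0},\qquad\vo\eqdef\frac{g\sqrt s}{p^0q^0}.
\]
A \emph{boost} is a Lorentz boost in (R) and a translation of $p$ in (N). Boosts preserve $\nu$ and $g$. The outgoing momenta are $q'=p+q-p'$ and
\[
p'=\frac{p+q}2+\frac g2\Big(\omega+\Big(\frac{p^0+q^0}{\sqrt s}-1\Big)(p+q)\frac{(p+q)\cdot\omega}{|p+q|^2}\Big).
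\]
They satisfy $e(p')+e(q')=e(p)+e(q)$ and $g(p',q')=g$. The scattering angle $\theta$ is the angle between $\omega$ and the unit vector $\omega_0$ for which $p'=p$. Then
\[
\bar g\eqdef g(p,p')=g\sin\tfrac\theta2,\qquad\tilde g\eqdef g(p,q')=g\cos\tfrac\theta2,\qquad\tilde s\eqdef s(p,q').
\]
The bracket in \eqref{Q} is even in $\omega$, so we may assume $\sigma(g,\theta)=\sigma(g,\pi-\theta)$. The measure $\vo\sigma\,d\omega dpdq$ is then invariant under each of the exchanges $p\leftrightarrow q$, $p'\leftrightarrow q'$ and $(p,q)\leftrightarrow(p',q')$. We write
\[
Q_+(F,H)\eqdef\int_\rth dq\int_\sph d\omega\ \vo\sigma\,F(p')H(q').
\]

The spaces $L^\infty_m$ and $L^1_m$ on $\Omega\times\rth$ have the norms
\[
\|F\|_{\infty,m}\eqdef\|e^mF\|_{L^\infty},\qquad M_m(F)\eqdef\|e^mF\|_{L^1},
\]
and $M_m(t)$ means $M_m(F(t))$. For nonnegative functions of $p$ we define
\begin{equation}\label{SI}
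S[H]\eqdef\int_\rth H\,d\nu,\qquad
\cI(G,H)\eqdef\iint G(p)H(q)\frac{\sqrt s}g\,d\nu(p)d\nu(q).
\end{equation}
We call $F$ a \emph{mild solution} if, for almost every $(y,p)$, the gain and loss terms of \eqref{Q} are locally integrable along $t\mapsto(t,y+t\hat p,p)$ and \eqref{BE} holds in integrated form on this line. Finally $\langle a\rangle=\sqrt{1+|a|^2}$, and $A\lesssim B$ means $A\le CB$.

\subsection{Main hypotheses on the collision kernel $\sigma$}
The kernel is a nonnegative Borel function, and we assume one of two conditions. The first is the \emph{wavelength bound}
\begin{equation}\label{A}
\int_\sph\sigma(g,\theta)\,d\omega\lesssim g^{-2},\qquad\sigma(g,\theta)\lesssim g^{-2}+\langle g\sin\theta\rangle^{-1}.
\end{equation}
It says that the total cross section is at most a multiple of the square of the de Broglie wavelength. A forward peak is allowed. The second is the \emph{soft interaction} condition: with $\Phi(g)\eqdef\sup_\theta\sigma(g,\theta)$ and some $g_0>0$,
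\begin{equation}\label{B}
\Phi(g)\lesssim g^{-2}+g^{-b},\qquad\int_\sph\sigma(g,\theta)\,d\omega\gtrsim\Phi(g)\quad\text{for }g\ge g_0.
\end{equation}
Here $\frac53<b\le2$ in (R) and $\frac43<b\le2$ in (N). Under \eqref{A} we set $b=2$. We also define
\begin{equation}\label{beta}
\beta\eqdef2-b\ \text{ in (R)},\qquad\beta\eqdef\frac{2-b}2\ \text{ in (N)},\qquad\text{so that }0\le\beta<\frac13.
\end{equation}
Either condition implies the second inequality in \eqref{A}, and also
\begin{equation}\label{rate}
\vo\int_\sph\sigma\,d\omega\lesssim\frac{\sqrt s}g\,\frac{1+g^{2-b}}{p^0q^0}.
\end{equation}

The following physical kernels satisfy \eqref{A}.
\begin{itemize}
\item In (R), every kernel whose squared amplitude, a constant multiple of $s\sigma$, is bounded. An example is the tree level scattering of fermions by exchange of a massive scalar.
\item In (N), the weak coupling kernel $\sigma=|\widehat V(\bar g)-\widehat V(\tilde g)|^2$ of \cite{BCEP,ESY}, for a radial potential with $|\widehat V(k)|\lesssim\langle k\rangle^{-1-\delta}$, $\delta>0$. This includes the screened Coulomb potential.
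\item In (N), the $s$-wave kernel $\sigma=a^2/(1+a^2g^2/4)$ of a cold atomic gas, and its unitary limit $4/g^2$.
\end{itemize}
Condition \eqref{B} holds for $\sigma=g^{-b}\sigma_0(\theta)$ with $\sigma_0$ bounded. In (R) these are soft interactions as in \cite{JS1}, with Grad's cutoff. In (N) they are the kernels $\vo\sigma=2|p-q|^\gamma\sigma_0(\theta)$ with $-1\le\gamma<-\frac13$.

\subsection{Main theorems}
In all three theorems we are in case (R) or (N), the kernel satisfies \eqref{A} or \eqref{B}, and $m\ge80$. We have not tried to optimize this number.

\begin{theorem}\label{main}
Let $\tau=-1$, and let $F_0\in L^1_m\cap L^\infty_m$ with $0\le F_0\le1$.
\begin{enumerate}
\item Equation \eqref{BE} has a unique mild solution $F\in L^\infty_{\rm loc}([0,\infty);L^\infty_m)$. It satisfies $0\le F\le1$, belongs to $L^\infty_{\rm loc}([0,\infty);L^1_m)$, and conserves mass, momentum and energy.
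\item If $F_0$ is smooth and all its derivatives of order $\ge0$ belong to $L^\infty_k$ for all $k$, then $F\in C^\infty([0,\infty)\times\Omega\times\rth)$, and $F$ has the same decay locally uniformly in time.
\item Under \eqref{A}, $F$ is the only mild solution with values in $[0,1]$ and with $M_1(t)$ locally bounded.
\end{enumerate}
\end{theorem}

In the whole space we can also describe the behavior for large times.

\begin{theorem}\label{scatter}
In Theorem \ref{main}, suppose that $\Omega=\rth$ and $g\sqrt s\int_\sph\sigma\,d\omega\lesssim1$. Then $F(t,x+t\hat p,p)$ converges in $L^1(\R^6)$ as $t\to\infty$. Under \eqref{B} it converges in $L^1_k$ for all $k<m-1$.
\end{theorem}

The Pauli principle enters the proof only as an upper bound on $F$. For the other statistics we therefore obtain a continuation criterion with no momentum weight.

\begin{theorem}\label{cont}
Let $\tau\in\{0,1\}$ and $0\le F_0\in L^1_m\cap L^\infty_m$. If the maximal solution in $L^\infty_m$ has a finite lifespan $T_*$, then $\sup_{t<T_*}\|F(t)\|_{L^\infty}=\infty$.
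\end{theorem}

\begin{remark}
We do not treat hard spheres, the relativistic M{\o}ller kernel, or kernels without angular cutoff. We do not prove convergence to equilibrium on the torus. For $\tau=0$ our result is only the criterion in Theorem \ref{cont}.
\end{remark}

\subsection{Main difficulties and the role of the energy}
The thresholds in \eqref{B} come from scaling. Take $\sigma=g^{-b}$ and neglect the rest energy. Then \eqref{BE} and the bound $F\le1$ are invariant under
\[
F\mapsto F(\lambda^{3-b}t,\lambda^{3-b}x,p/\lambda)\ \text{ in (R)},\qquad
F\mapsto F(\lambda^{4-b}t,\lambda^{3-b}x,p/\lambda)\ \text{ in (N)}.
\]
For $b\le2$ and $\lambda\to\infty$, these maps compress a solution to arbitrarily short times. Thus the Pauli principle alone provides no time scale. The energy, however, is multiplied by $\lambda^{3b-5}$ in (R) and by $\lambda^{3b-4}$ in (N). It is subcritical exactly when $b>\frac53$ and $b>\frac43$, respectively.

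The difficulty is to exploit this. The energy is an $L^1$ quantity in $x$, the collision operator is local in $x$, and the equation has no smoothing effect. In (R) there is a further obstacle. Fast particles all have nearly the same speed, and the Jacobian of $p\mapsto\hat p$ is $(p^0)^{-5}$. Dispersive estimates imported from the Newtonian theory therefore lose too many powers of the energy.

\subsection{Outline of the proof of the main theorem}
We first show that a freely moving gas with $0\le F\le1$ and total mass $N$ satisfies
\begin{equation}\label{heur}
\iint\cI(F,F)\,dxdt\lesssim N^{4/3}.
\end{equation}
The left side counts collisions for the cross section $g^{-2}$. No momentum weight appears on the right.

On a time interval, the nonlinear solution lies below the free solution obtained by taking its supremum along each line. The mass of this majorant is at most the initial mass plus the number of collisions. If $E$ is the total energy, then the particles of energy $\lambda$ have mass at most $E/\lambda$. By \eqref{heur} we expect each of them to meet another at most $\lambda^\beta(E/\lambda)^{1/3}$ times, and this is small for large $\lambda$. Collisions with much slower particles are handled directly under \eqref{A}, and by a Povzner type inequality under \eqref{B}. The resulting estimate closes on time intervals whose length depends only on $E$. We then improve the decay of the majorant in finitely many steps. A dispersive estimate finally turns these integral bounds into pointwise bounds.

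\subsection{Some useful pointwise estimates}
The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{pointwise}
We have
\begin{equation}\label{g.e}
g^2\le4e(p)e(q),\qquad e(p)\lesssim\langle g\rangle^2e(q),\qquad|p-q|\lesssim g\,e(q)\ \text{ if }g\le1,
\end{equation}
and in (N) also $g^2\le8\max\{e(p),e(q)\}$. In every collision,
\begin{equation}\label{split}
\sqrt{e(p')}\ge\cos\tfrac\theta2\sqrt{e(p)}-\sin\tfrac\theta2\sqrt{e(q)}.
\end{equation}
Moreover $\nu\{e\le\Lambda\}\lesssim\Lambda^2$ in (R) and $\nu\{e\le\Lambda\}\lesssim\Lambda^{3/2}$ in (N). If $0\le G,H\le1$, then
\begin{gather}
\sup_p\int_\rth H(q)\frac{\sqrt s}g\,d\nu(q)\lesssim S[H]^{2/3}+\iota S[H],\label{pot}\\
\cI(G,H)\lesssim(S[G]S[H])^{5/6}+\iota S[G]S[H],\label{I.S}\\
\cI(H,H)\lesssim\int_\rth eH\,dp.\label{I.e}
\end{gather}
\end{lemma}

The second lemma is a Carleman representation. In (R) it is a form of the dual representation in \cite{JS1,St}.

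\begin{lemma}\label{carleman}
For fixed $p$ and measurable $w\ge0$,
\begin{equation}\label{carl}
\int_\rth dq\int_\sph d\omega\ \vo\sigma\,w(q',\bar g^2)
=\frac{4\pi}{p^0}\int_\rth\frac{d\nu(q')}{\tilde g\sqrt{\tilde s}}\int_0^\infty dk\ s\,\sigma(g,\theta)\,w(q',k),
\end{equation}
where on the right $g^2=k+\tilde g^2$ and $\sin^2\frac\theta2=k/g^2$.
\end{lemma}

\subsection{Related literature}
For classical particles, renormalized solutions with large data were constructed in \cite{DL}, and in the relativistic case in \cite{DE}. For Newtonian fermions, apart from the theorem of Dolbeault \cite{Do}, global weak solutions were obtained by Lions \cite{Li} and Lu \cite{Lu2}, without uniqueness. The spatially homogeneous problem is studied in \cite{Lu1,EMV}. Unique global solutions in perturbative regimes are constructed in \cite{OW} and, for the relativistic quantum equation, in \cite{BJY}. Recently Golding and Henderson \cite{GH} obtained global smooth solutions with large data for the inhomogeneous Landau--Fermi--Dirac equation, whose collision operator is a diffusion. We know of no earlier global regularity or uniqueness theorem for general inhomogeneous data with the physical kernels listed above.

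Several of our tools have a history. Bounds by free solutions go back to \cite{IS}. The Newtonian case of Proposition \ref{free} below follows from the Strichartz estimates of Castella and Perthame \cite{CP}, and such estimates were applied to the Boltzmann equation with small data in \cite{Ar}. Serre \cite{Se1,Se2} introduced space-time determinant estimates into kinetic theory. The multilinear Kakeya inequality is due to Bennett, Carbery and Tao \cite{BCT} and, at the endpoint, to Guth \cite{Gu}. The link between determinants and the measure of convex sets is taken from Oberlin \cite{Ob} and Gressman \cite{Gr}. The passage from integral to pointwise bounds is in the spirit of Guo \cite{Guo}.

\subsection{Outline}
In Section \ref{sec:free} we prove \eqref{heur}. Section \ref{sec:local} contains the local theory. The estimate at the level of the energy is proved in Section \ref{sec:energy}, and higher moments and pointwise bounds follow in Section \ref{sec:high}. The theorems are proved in Section \ref{sec:proofs}.

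\section{Space-time estimates for free transport}\label{sec:free}

This section is devoted to the following estimate. For $G=G(y,p)$ we write $G_{t,x}(p)\eqdef G(x-t\hat p,p)$.

\begin{proposition}\label{free}
Let $G\in L^1(\Omega\times\rth)$ with $0\le G\le1$, and let $I$ be an interval. Then
\[
\int_Idt\int_\Omega dx\,\Big(S[G_{t,x}]^{5/3}+\iota S[G_{t,x}]^2\Big)\le C_I\|G\|_{L^1}^{4/3},
\]
where $C_I\lesssim1$ if $\Omega=\rth$, and $C_I\lesssim1+|I|$ if $\Omega=\mathbb T^3$.
\end{proposition}

We use the endpoint multilinear Kakeya inequality in the following form; see \cite{Gu,BG} and \cite[Theorem 1]{CV}. Let $T_j\subset\R^4$ be finitely many tubes of radius one around lines with unit directions $u_j$, and let $a_j\ge0$. Then, with an absolute constant $C$,
\begin{equation}\label{kakeya}
\int_{\R^4}\Big(\sum_{j_1,\dots,j_4}|\det(u_{j_1},\dots,u_{j_4})|\prod_{i=1}^4a_{j_i}1_{T_{j_i}}\Big)^{1/3}\le C\Big(\sum_ja_j\Big)^{4/3}.
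\end{equation}
For $H=H(p)\ge0$ define
\[
\cD[H]\eqdef\int_{\R^{12}}|\det(p_1^\mu,p_2^\mu,p_3^\mu,p_4^\mu)|\prod_{i=1}^4H(p_i)\,d\nu(p_i).
\]
We bound $\cD$ from above in Lemma \ref{upper} and from below in Lemma \ref{lower}.

\begin{lemma}\label{upper}
If $0\le G\in L^1(\R^6)$, then $\int_{\R^4}\cD[G_{t,x}]^{1/3}\,dtdx\lesssim\|G\|_{L^1}^{4/3}$.
\end{lemma}

\begin{proof}
By approximation almost everywhere and Fatou's lemma, we may assume that $G$ is continuous with compact support. Let $T_\delta(y,p)$ be the open tube of radius $\delta$ around the line $\{(t,y+t\hat p)\}$. Its direction is $u(p)=(1,\hat p)/\langle\hat p\rangle$. By scaling, \eqref{kakeya} holds with the same constant for tubes of radius $\delta$, provided each $1_T$ is replaced by $\delta^{-3}1_T$.

Approximate $G\,dydp$ weakly by finite sums of point masses with the same total mass. The integrand in \eqref{kakeya} is lower semicontinuous in the parameters of the four tubes. Hence Fatou's lemma gives
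\[
\int_{\R^4}\Big(\int_{\R^{12}}|\det(u(p_1),\dots,u(p_4))|\prod_{i=1}^4G^\delta(t,x,p_i)\,dp_i\Big)^{1/3}dtdx\le C\|G\|_{L^1}^{4/3},
\]
where $G^\delta(t,x,p)=\delta^{-3}\int1_{T_\delta(y,p)}(t,x)G(y,p)\,dy$. This last integral is over an ellipsoid with center $x-t\hat p$ and semi-axes $\delta,\delta,\delta\langle\hat p\rangle$. So $G^\delta\to\frac{4\pi}3\langle\hat p\rangle G_{t,x}(p)$ as $\delta\to0$. Since $\langle\hat p\rangle u(p)\,dp=p^\mu d\nu(p)$, one more use of Fatou's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{lower}
If $0\le H\le1$, then $\cD[H]\gtrsim S[H]^5+\iota S[H]^6$.
\end{lemma}

\begin{proof}
Regard $\nu$ as a measure on $\R^4$ through $p\mapsto p^\mu$. We claim that every convex set $U\subset\R^4$ containing the origin satisfies
\begin{equation}\label{convex}
\nu(U)+\iota\,\nu(U)^2\lesssim|U|.
\end{equation}
The map $(r,p)\mapsto rp^\mu$ has Jacobian $r^3/p^0$, and $rp^\mu\in U$ if $p^\mu\in U$ and $0<r<1$. Thus $\nu(U)\le4|U|$. In (R), formula \eqref{phase} below shows that $\nu*\nu$ has density $2\pi g/\sqrt s\le2\pi$ on its support. Since $U+U=2U$, we get $\nu(U)^2\le(\nu*\nu)(2U)\le32\pi|U|$. This proves \eqref{convex}.

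By monotone convergence we may assume that $H$ has compact support and that $S=S[H]>0$. Let $Z\subset\R^4$ be the symmetric convex body with support function
\[
h(\xi)=\frac1S\int_\rth|\xi\cdot p^\mu|\,H\,d\nu,
\]
where the product is Euclidean. It has nonempty interior, because hyperplanes through the origin are $\nu$-null. The volume formula for zonoids \cite[Section 5.3]{Sch} gives
\[
|Z|=\frac{2^4}{4!}\,\frac{\cD[H]}{S^4}.
\]
By John's ellipsoid theorem, $Z$ lies in a parallelepiped $U=\{P:|\xi_i\cdot P|\le1,\ 1\le i\le4\}$ with $|U|\lesssim|Z|$. Then $h(\xi_i)\le1$. By Markov's inequality, at least half of the mass of $H\,d\nu$ lies in $8U$. As $H\le1$, it follows that $\nu(8U)\ge S/2$. Now \eqref{convex} gives $S+\iota S^2\lesssim\cD[H]/S^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{free}]
For $\Omega=\rth$ we combine the two lemmas. For $\Omega=\mathbb T^3$ we are in (R), so $|\hat p|<1$. It suffices to treat $I=[0,1]$. Extend $G$ periodically and restrict it to the points $y$ within distance one of a fixed period cell. This does not change $G_{t,x}$ for $t\in I$ and $x$ in the cell, and it multiplies the mass by a bounded factor. The estimate on $\rth$ then applies.
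\end{proof}

Together with \eqref{I.S}, this proves \eqref{heur}.

\section{Estimates for the collision operator and local solutions}\label{sec:local}

\begin{proposition}\label{local}
Let $m\ge8$ and $0\le F_0\in L^1_m\cap L^\infty_m$, with $F_0\le1$ if $\tau=-1$. There is a unique maximal mild solution $F\in L^\infty_{\rm loc}([0,T_*);L^\infty_m)$. It is nonnegative, and $F\le1$ if $\tau=-1$. The solution and its gain and loss terms belong to $L^\infty_{\rm loc}([0,T_*);L^1_m)$, and mass, momentum and energy are conserved. If $T_*<\infty$, then $\|F(t)\|_{\infty,m}$ is unbounded on $[0,T_*)$.
\end{proposition}

For $h=h(q)\ge0$ define
\[
\cK h(p)\eqdef\int_\rth h(q)e(q)^4\big(1+|p-q|^{-3/2}\big)\,dq.
\]
The function $e(q)^{-3}(1+|p-q|^{-3/2})$ is bounded in $L^{4/3}_q$ uniformly in $p$. Therefore
\begin{equation}\label{K.holder}
\sup_p\cK h(p)\lesssim|h|_*\eqdef\Big(\int_\rth h^4e^{28}\,dq\Big)^{1/4}.
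\end{equation}
Jang and Strain \cite{JS1} observed that $\iint\vo\sigma\,h(q')\,d\omega dq$ may diverge even when $h$ decays exponentially. We restore convergence with a weight.

\begin{lemma}\label{gain}
For $h\ge0$,
\begin{equation}\label{gain.est}
\int_\rth dq\int_\sph d\omega\ \vo\sigma\Big[h(q)+h(q')\min\Big\{1,\frac{e(p)}{e(p')}\Big\}^3\Big]\lesssim\cK h(p).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{g.e} we have $e(q)^2(1+g^{-3/2})\lesssim e(q)^4(1+|p-q|^{-3/2})$. By \eqref{rate} and \eqref{g.e} we have $\vo\int\sigma\,d\omega\lesssim1+g^{-1}$. This proves the bound for $h(q)$.

For the other term put $L=4e(p)e(q')$. Then \eqref{g.e} gives
\[
\frac{e(p)}{e(p')}\le\frac L{g^2},\qquad
\langle\tilde g\rangle^2\lesssim L\lesssim\langle\tilde g\rangle^2e(q')^2,\qquad
\frac s{p^0q'^0}\lesssim\max\Big\{1,\frac{g^2}L\Big\}.
\]
Since $g\sin\theta\ge\min\{\bar g,\tilde g\}$, we have $\sigma\lesssim g^{-2}+\bar g^{-1}+\langle\tilde g\rangle^{-1}$. By \eqref{carl}, the coefficient of $h(q')\,dq'$ is at most a constant times
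\begin{multline*}
\frac1{\tilde g}\int_0^\infty\Big(\frac1{k+\tilde g^2}+\frac1{\sqrt k}+\frac1{\langle\tilde g\rangle}\Big)\min\Big\{1,\frac L{k+\tilde g^2}\Big\}^2dk\\
\lesssim\frac1{\tilde g}\Big(\Big(\frac L{\tilde g^2}\Big)^{1/4}+\sqrt L+\frac L{\langle\tilde g\rangle}\Big)
\lesssim e(q')^2\big(1+\tilde g^{-3/2}\big).
\end{multline*}
The first inequality of the proof, with $q'$ in place of $q$, gives the result.
\end{proof}

We record two consequences. If $e(p')\ge e(q')$, then $e(p')\ge e(p)/2$, and so
\[
e(p')^{-m}\lesssim e(p)^{-m}\min\{1,e(p)/e(p')\}^3.
\]
Exchanging $p'$ and $q'$ in the opposite case, we obtain
\begin{equation}\label{tame}
e^m|Q_+(F,H)|\lesssim\|F\|_{\infty,m}\,\cK|H|+\|H\|_{\infty,m}\,\cK|F|.
\end{equation}
Next let $0\le F\le K$. By symmetry we may restrict $Q_+(F,F)$ to $e(q')\ge e(p')$, where
\[
1\lesssim e(p)^{-9}e(q')^{12}\min\{1,e(p)/e(p')\}^3.
\]
We bound $F(p')$ by $K$ and use \eqref{gain.est} and \eqref{K.holder} with $h=e^{12}F$. This gives
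\begin{equation}\label{Q.W}
Q_+(F,F)(p)\le C_K\,e(p)^{-9}\Big(\int_\rth e^{76}F\,dq\Big)^{1/4}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{local}]
Every monomial in \eqref{Q} contains $F'F'_*$ or $FF_*$. Since $\cK(e^{-m})\lesssim1$, estimates \eqref{gain.est} and \eqref{tame} show that $Q$ is a sum of bounded multilinear maps on $L^\infty_m$. It is thus Lipschitz on bounded sets, which gives uniqueness. The symmetries of the collision measure and the inequality $e(p')^m\lesssim e(p)^m+e(q)^m$ also give
\[
\int_\Omega dx\int\vo\sigma\,e(p)^m\big(|FF_*|+|F'F'_*|\big)\,d\omega dpdq\lesssim\|F\|_{\infty,m}M_m(F).
\]

Let $\bar F$ be the truncation of $F$ to $[0,1]$ if $\tau=-1$, and to $[0,\infty)$ otherwise. Picard iteration in $L^\infty_m$ solves the equation with right side $Q(\bar F)$, for a time depending only on $\|F_0\|_{\infty,m}$. By the last estimate the iterates are bounded in $L^1_m$, and hence so is their limit. We have $Q(\bar F)\ge0$ where $F\le0$. If $\tau=-1$, we also have $Q(\bar F)\le0$ where $F\ge1$. Following each line, we conclude that $F=\bar F$. The conservation laws follow from the symmetries, and the last assertion follows by continuation.
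\end{proof}

Put $\Theta\eqdef(1+\tau F')(1+\tau F'_*)$ and $\Delta w\eqdef w(p')+w(q')-w(p)-w(q)$. For $|w|\lesssim e^m$ the same symmetries give
\begin{equation}\label{weak}
\frac d{dt}\iint wF\,dpdx=\int_\Omega dx\int_{e(p)\ge e(q)}\vo\sigma\,FF_*\Theta\,\Delta w\ d\omega dpdq.
\end{equation}

\section{Estimates at the level of the energy}\label{sec:energy}

In this section and the next, $F$ is a nonzero solution from Proposition \ref{local} with $m\ge80$, and we assume that
\begin{equation}\label{bounded}
0\le F\le K\quad\text{on }[0,T_*).
\end{equation}
Constants may depend on $\sigma$, $m$ and $K$. We write $E\eqdef M_1(F_0)=M_1(t)$.

The letters $\lambda$ and $\kappa$ denote dyadic numbers $1,2,4,\dots$, and $F_\lambda\eqdef F1_{\lambda\le e<2\lambda}$. For $I=[t_0,t_1]\subset[0,T_*)$ we define
\[
G^I(y,p)\eqdef\sup_{t\in I}F(t,y+t\hat p,p),\qquad
N_\lambda(I)\eqdef\iint_{\lambda\le e<2\lambda}G^I\,dydp.
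\]
Our goal here is the following estimate.

\begin{proposition}\label{energy}
There is $T_0>0$, depending only on $E$, $K$ and $\sigma$, such that $N_\lambda(I)\lesssim E/\lambda$ for all $\lambda$ whenever $|I|\le T_0$.
\end{proposition}

For $\Lambda>0$ and $\kappa\le\lambda$, we count collisions with the quantities
\begin{align*}
\cC(\Lambda)&\eqdef\int_Idt\int_\Omega dx\int_{\max\{e(p),e(q)\}\ge\Lambda}\vo\sigma\,FF_*\,d\omega dpdq,\\
R(\lambda,\kappa)&\eqdef\int_Idt\int_\Omega dx\ \cI(F_\lambda,F_\kappa).
\end{align*}
By \eqref{bounded} we have $Q(F)\le CQ_+(F,F)$. Therefore
\[
G^I(y,p)\le F(t_0,y+t_0\hat p,p)+C\int_IQ_+(F,F)(t,y+t\hat p,p)\,dt.
\]
If an outgoing particle has energy at least $\lambda$, then one of the incoming particles has energy at least $\lambda/2$. Integrating, we find for $1\le n\le m$ that
\begin{equation}\label{N.C}
N_\lambda\lesssim\lambda^{-n}M_n(t_0)+\cC(\lambda/2).
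\end{equation}
In the other direction we have two bounds.

\begin{lemma}\label{bilinear}
Let $r(\lambda,\kappa)=\kappa^2/\lambda$ in (R) and $r(\lambda,\kappa)=\kappa^{3/2}/\lambda^{1/2}$ in (N). Then
\begin{align}
R(\lambda,\kappa)&\lesssim r(\lambda,\kappa)\int_I\|F_\lambda(t)\|_{L^1}\,dt,\label{R1}\\
R(\lambda,\kappa)&\lesssim C_I\,(\kappa/\lambda)^{(1-\iota)/4}(N_\lambda N_\kappa)^{2/3}.\label{R2}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{R1} we use $F_\kappa\le K1_{e<2\kappa}$. In (R) the bound follows from \eqref{pot} and $p^0\ge\lambda$. In (N) it follows from
\[
\int_{|q|\le2\sqrt\kappa}\frac{dq}{|p-q|}\lesssim\frac{\kappa^{3/2}}{\sqrt\kappa+|p|}\lesssim\frac{\kappa^{3/2}}{\sqrt{e(p)}}.
\]

For \eqref{R2} let $S_\lambda=S[F_\lambda(t,x,\cdot)]$. Since $F(t,x,\cdot)\le G^I_{t,x}\le K$ for $t\in I$, Proposition \ref{free} gives
\[
\int_I\int_\Omega\big(S_\lambda^{5/3}+\iota S_\lambda^2\big)\,dxdt\lesssim C_IN_\lambda^{4/3}.
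\]
Then \eqref{I.S} and the Cauchy--Schwarz inequality prove \eqref{R2} in (R), and also in (N) when $\kappa>\lambda/8$. In (N) with $\kappa\le\lambda/8$ we have $|p-q|\gtrsim\sqrt\lambda$ and $S_\lambda S_\kappa\lesssim(\lambda\kappa)^{3/2}$. Hence
\[
\cI(F_\lambda,F_\kappa)\lesssim\lambda^{-1/2}S_\lambda S_\kappa\lesssim(\kappa/\lambda)^{1/4}(S_\lambda S_\kappa)^{5/6},
\]
and we conclude in the same way.
\end{proof}

Under \eqref{A}, the bound \eqref{rate} gives directly
\begin{equation}\label{C.A}
\cC(\Lambda)\lesssim\sum_{\lambda>\Lambda/2}\ \sum_{\kappa\le\lambda}R(\lambda,\kappa).
\end{equation}
Under \eqref{B} there is an extra factor $1+g^{2-b}\lesssim\lambda^\beta$, by Lemma \ref{pointwise}. We cannot afford it when $\kappa\ll\lambda$. The next lemma removes those terms, using that a fast particle loses energy when it hits a slow one. Define
\[
\cH(\Lambda)\eqdef\sum_{\lambda\ge\kappa>\Lambda/2}\lambda^\beta R(\lambda,\kappa).
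\]
By \eqref{rate}, $\cH(\Lambda)$ controls the collisions in which both incoming energies are at least $\Lambda$.

\begin{lemma}\label{povzner}
Assume \eqref{B}. For $1\le n\le m$, with a constant independent of $I$,
\[
\sup_{\Lambda>0}\Lambda^n\cC(\Lambda)\lesssim M_n(t_0)+\sup_{\Lambda>0}\Lambda^n\cH(\Lambda).
\]
\end{lemma}

\begin{proof}
By \eqref{B} there is $\theta_0\in(0,\frac\pi2)$ such that, for $g\ge g_0$, the angles $\theta\in[\theta_0,\pi-\theta_0]$ carry at least half of $\int\sigma\,d\omega$. Put $c_0=\frac14\sin^2\frac{\theta_0}2$. For small $\eta\in(0,c_0]$ consider the set of collisions
\[
\cG\eqdef\{e(p)\ge2\Lambda,\ e(q)\le\eta\Lambda,\ \theta_0\le\theta\le\pi-\theta_0\}.
\]
On $\cG$ we have $g\ge g_0$ by \eqref{g.e}, provided $\eta$ is small. By \eqref{split} and its version for $q'$, we also have $e(p'),e(q')\ge c_0e(p)\ge2c_0\Lambda$ there. Write $\int_\cG$ for the integral over $I\times\Omega\times\cG$ against $\vo\sigma\,d\omega dpdqdxdt$. In what follows, constants do not depend on $\eta$. The choice of $\theta_0$ gives
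\begin{equation}\label{p1}
\cC(2\Lambda)\lesssim\int_\cG FF_*+\cH(\eta\Lambda).
\end{equation}

We first insert the quantum factor $\Theta$. In all three statistics, $\Theta\ge1-F'-F'_*$. Since $\cG$ is symmetric in $p'$ and $q'$,
\[
\int_\cG FF_*\le\int_\cG FF_*\Theta+2K\int_\cG F(p)F(q').
\]
In the last integral we keep only the restriction on $\theta$ and the conditions $e(p),e(q')\ge\eta\Lambda$, and we apply \eqref{carl}. The restriction on $\theta$ gives $k\lesssim\tilde g^2$, so that $g$ and $s$ are comparable to $\tilde g$ and $\tilde s$. By \eqref{B}, the integral over this range of $k$ satisfies
\[
\frac1{\tilde g\sqrt{\tilde s}}\int s\sigma\,dk\lesssim\frac{\sqrt{\tilde s}}{\tilde g}\big(1+\tilde g^{2-b}\big).
\]
This is the majorant in \eqref{rate} for the pair $(p,q')$. Consequently
\begin{equation}\label{p2}
\int_\cG FF_*\le\int_\cG FF_*\Theta+C\cH(\eta\Lambda).
\end{equation}

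Now let $w=(e-\Lambda)_+=e-\min\{e,\Lambda\}$, and suppose $e(p)\ge e(q)$. As a function of $e$, $w$ is superadditive and $1$-Lipschitz. So $\Delta w\le\min\{e(q),\Lambda\}$, and $\Delta w=0$ if $e(p)<\Lambda/2$. On $\cG$, one outgoing energy is at least $\Lambda$ and the other is at least $2c_0\Lambda$. Hence on $\cG$,
\[
\Delta w=-\Delta\min\{e,\Lambda\}\le(\eta-2c_0)\Lambda\le-c_0\Lambda.
\]
Altogether,
\[
\Lambda^{-1}\Delta w\le-c_01_\cG+\eta1_{e(p)\ge\Lambda/2}+1_{e(q)>\eta\Lambda}.
\]
We integrate \eqref{weak} over $I$ and use $0\le w\le\Lambda^{1-n}e^n$ and $0\le\Theta\lesssim1$. With \eqref{p1} and \eqref{p2}, this gives
\[
\cC(2\Lambda)\le C\big(\Lambda^{-n}M_n(t_0)+\eta\,\cC(\Lambda/2)+\cH(\eta\Lambda)\big).
\]
The quantity $\sup_\Lambda\Lambda^n\cC(\Lambda)$ is finite by Proposition \ref{local}. Multiply by $(2\Lambda)^n$, take the supremum, and choose $\eta$ with $4^mC\eta\le\frac12$.
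\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
Let $|I|\le1$, put $X\eqdef\sup_\lambda\lambda N_\lambda(I)$, and let $\varrho\ge1$.

Assume \eqref{A}. By \eqref{R1} we have $\lambda R\lesssim r|I|E$. By \eqref{R2},
\begin{align*}
\lambda R&\lesssim\lambda^{1/3}\kappa^{-2/3}X^{4/3}=r^{-1/3}X^{4/3}&&\text{in (R)},\\
\lambda R&\lesssim\lambda^{1/12}\kappa^{-5/12}X^{4/3}\le r^{-1/6}X^{4/3}&&\text{in (N)}.
\end{align*}
We use \eqref{R1} when $r\le\varrho$ and these bounds when $r>\varrho$. Since $r$ is geometric in $\kappa$,
\[
\lambda\sum_{\kappa\le\lambda}R(\lambda,\kappa)\lesssim\varrho|I|E+\varrho^{-1/6}X^{4/3}.
\]
By \eqref{N.C} and \eqref{C.A}, it follows that $X\lesssim E+\varrho|I|E+\varrho^{-1/6}X^{4/3}$.

Assume instead \eqref{B}. We have $\Lambda\cH(\Lambda)\le2\sum_{\kappa\le\lambda}\kappa\lambda^\beta R(\lambda,\kappa)$. By \eqref{R2} and \eqref{beta}, the terms with $\lambda>\varrho$ contribute at most a constant times
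\[
X^{4/3}\sum_{\lambda>\varrho}\sum_{\kappa\le\lambda}\kappa^{1/3}\lambda^{\beta-2/3}\lesssim\varrho^{\beta-1/3}X^{4/3}.
\]
Therefore \eqref{N.C} and Lemma \ref{povzner} with $n=1$ give
\begin{equation}\label{X.B}
X\lesssim E+\varrho^2\int_I\int_\Omega\cI(F,F)\,dxdt+\varrho^{\beta-1/3}X^{4/3}.
\end{equation}
By \eqref{I.e}, the integral is at most $C|I|E$.

Under either hypothesis we have found constants $c>0$ and $C_1\ge1$ such that
\[
X\le C_1\big(E+\varrho^2|I|E+\varrho^{-c}X^{4/3}\big).
\]
Choose $\varrho$ with $\varrho^{-c}(4C_1E)^{4/3}\le E$, and set $T_0=\varrho^{-2}$. If $|I|\le T_0$, then $X\le4C_1E$ implies $X\le3C_1E$. For fixed $t_0$, $X$ is a continuous function of $t_1$, because its increments are bounded by $\int M_1(Q(F))\,dt$. Moreover $X\le E$ at $t_1=t_0$. Hence $X\le3C_1E$.
\end{proof}

\section{Higher moments and pointwise bounds}\label{sec:high}

We keep the assumption \eqref{bounded} and suppose that $T_*<\infty$. In this section, constants may also depend on $T_*$ and on the norms of $F_0$ in $L^1_m$ and $L^\infty_m$.

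\subsection{Propagation of moments}

\begin{proposition}\label{moments}
Uniformly in $t_1<T_*$, we have $N_\lambda([0,t_1])\lesssim\lambda^{-(m-1)}$. In particular $M_{76}(t)$ is bounded on $[0,T_*)$.
\end{proposition}

\begin{proof}
Let $I=[0,t_1]$. The quantity $N_\lambda$ is subadditive in the interval, so Proposition \ref{energy} gives $N_\lambda\lesssim\lambda^{-1}$. It suffices to prove, for $1\le n\le m-1$, that
\begin{equation}\label{step}
N_\lambda\lesssim\lambda^{-n}\quad\Longrightarrow\quad N_\lambda\lesssim\lambda^{-n-\varepsilon},
\qquad\varepsilon\eqdef\min\Big\{\frac1{100},\frac13-\beta\Big\}.
\end{equation}
The hypothesis of \eqref{step} and \eqref{R2} give
\begin{equation}\label{R3}
R(\lambda,\kappa)\lesssim(\lambda\kappa)^{-2n/3}.
\end{equation}

Under \eqref{B}, this yields $\cH(\Lambda)\lesssim\langle\Lambda\rangle^{\beta-4n/3}\le\Lambda^{-n-\varepsilon}$. Then \eqref{step} follows from Lemma \ref{povzner} and \eqref{N.C}.

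Under \eqref{A}, we first bound $M_k$ for $k=n+0.3$. If $e(p)\ge e(q)$, then
\[
\Delta(e^k)\le(e(p)+e(q))^k-e(p)^k\lesssim e(p)^{k-1}e(q).
\]
So \eqref{weak} gives
\[
M_k(t_1)\le M_k(0)+C\sum_{\kappa\le\lambda}\lambda^{k-1}\kappa\,R(\lambda,\kappa).
\]
In both (R) and (N) we have $r\le\kappa^{3/2}\lambda^{-1/2}$. By \eqref{R1}, the terms with $\kappa\le\sqrt\lambda$ contribute at most $C\int_IM_k\,dt$. For $\kappa>\sqrt\lambda$ we have $\kappa^{1-2n/3}\le\kappa^{1/3}\lambda^{-(n-1)/3}$. By \eqref{R3}, these terms contribute at most $C\sum_\lambda\lambda^{k-n-1/3}<\infty$. Gronwall's inequality now bounds $M_k$ on $[0,T_*)$.

It follows that $\|F_\lambda(t)\|_{L^1}\lesssim\lambda^{-k}$. We use \eqref{R1} for $\kappa\le\lambda^{0.52}$ and \eqref{R3} for larger $\kappa$. This gives
\[
\sum_{\kappa\le\lambda}R(\lambda,\kappa)\lesssim\lambda^{0.28-k}+\lambda^{-1.52\cdot2n/3}\lesssim\lambda^{-n-0.01}.
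\]
Then \eqref{step} follows from \eqref{C.A} and \eqref{N.C}.
\end{proof}

\subsection{The pointwise bound}

\begin{proposition}\label{sup}
The norm $\|F(t)\|_{\infty,m}$ is bounded on $[0,T_*)$.
\end{proposition}

\begin{proof}
Let $W(t,x)=(\int e^{76}F\,dp)^{1/4}$. By Proposition \ref{moments}, $W(t,\cdot)$ is bounded in $L^4(\Omega)$. By \eqref{Q.W},
\[
F(t,x,p)\le F_0(x-t\hat p,p)+Ce(p)^{-9}\int_0^tW\big(t',x-(t-t')\hat p\big)\,dt'.
\]
We take the norm $|\cdot|_*$ from \eqref{K.holder} in the variable $p$. The map $p\mapsto\hat p$ is injective and $dp=(p^0)^5d\hat p$. For $0\le t'<t<T_*$ it follows that
\[
\int_\rth e(p)^{-8}W\big(t',x-(t-t')\hat p\big)^4\,dp\lesssim(t-t')^{-3}\|W(t')\|_{L^4(\Omega)}^4.
\]
On the torus we have also used $|\hat p|<1$ and $T_*<\infty$. By Minkowski's inequality,
\[
|F(t,x,\cdot)|_*\lesssim\|F_0\|_{\infty,m}+\int_0^t(t-t')^{-3/4}\,dt'\lesssim1
\]
for almost every $x$. Thus $\cK F\lesssim1$, and \eqref{tame} gives
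\[
\|F(t)\|_{\infty,m}\le\|F_0\|_{\infty,m}+C\int_0^t\|F(t')\|_{\infty,m}\,dt'.
\]
Gronwall's inequality finishes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Global existence}
By Propositions \ref{local} and \ref{sup}, a solution that satisfies \eqref{bounded} has $T_*=\infty$. This is Theorem \ref{cont}. For fermions \eqref{bounded} holds with $K=1$, and we obtain part (1) of Theorem \ref{main}.

\subsection{Regularity and uniqueness}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Since $\cK F$ is bounded on finite time intervals, \eqref{tame} and the local theory show that $F\in L^\infty_{\rm loc}([0,\infty);L^\infty_k)$ for every $k\ge m$.

Let $Z$ denote any of the vector fields $\partial_{x_i}$ and $p^0\partial_{p_i}$. The latter generate the boosts. Each multilinear term of $p^0Q$ commutes with boosts and with translations in $x$, and a bounded set of boosts changes $e$ by a bounded factor. By dominated convergence, these terms preserve continuity, and $Z$ acts on them by the Leibniz rule. No derivative falls on $\sigma$. The iterated $Z$-derivatives of $1/p^0$ are bounded multiples of $1/p^0$. Moreover
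\[
[p^0\partial_{p_i},\hat p\cdot\nabla_x]=\partial_{x_i}-\iota\,\hat p_i\,\hat p\cdot\nabla_x,
\]
and the coefficients on the right are bounded together with their $Z$-derivatives.

Let $\mathcal Y_{j,k}$ be the space of functions whose $Z$-derivatives of order at most $j$ are continuous and belong to $L^\infty_k$. We have shown that $Q$ is a sum of bounded multilinear maps on $\mathcal Y_{j,k}$. Free transport is bounded on this space for bounded times. Hence Picard iteration gives a local solution in $\mathcal Y_{j,k}$, which equals $F$ by uniqueness. For $j=0$ it is global. For $j\ge1$, the equation for the derivatives of order $j$ is linear in those derivatives, with coefficients and sources controlled by the norm in $\mathcal Y_{j-1,k}$. By Gronwall's inequality and induction on $j$, all these norms are bounded on finite time intervals. Time derivatives are obtained from \eqref{BE}.
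\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (3)]
Let $\tilde F$ be another such solution on $[0,T]$, and put $f=|\tilde F-F|\le1$. By \eqref{rate} and \eqref{I.e}, $Q(\tilde F)$ is integrable on $[0,T]\times\Omega\times\rth$. Hence
\[
D(t)\eqdef\iint\sup_{t'\le t}f(t',y+t'\hat p,p)\,dydp
\]
is finite, continuous and nondecreasing, and $D(0)=0$. With the obvious notation $\tilde\Theta$,
\[
|\tilde F\tilde F_*\tilde\Theta-FF_*\Theta|\le ff_*+fF_*+Ff_*+FF_*(f'+f'_*).
\]
We integrate this inequality against the collision measure. By the symmetries, the result controls $\|Q(\tilde F)-Q(F)\|_{L^1}$. The functions $\cK F$ and $Q_+(F,F)$ are bounded, so the terms that are linear in $f$ contribute at most $C\|f\|_{L^1}$. For the term $ff_*$ we use \eqref{rate}, \eqref{I.S} and Proposition \ref{free}. This gives
\[
D(t)\le C\int_0^tD(t')\,dt'+CD(t)^{4/3}.
\]
If $D(t_0)=0$, both terms on the right can be absorbed for $t$ slightly larger than $t_0$. Therefore $D\equiv0$.
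\end{proof}

\subsection{Scattering}
We use the following theorem of Serre \cite{Se1,Se2}. If $A\in L^1(\R^4)$ is a field of symmetric nonnegative $4\times4$ matrices whose row divergence is a finite measure, then
\begin{equation}\label{serre}
\int_{\R^4}(\det A)^{1/3}\le C\|\operatorname{Div}A\|_{\mathcal M}^{4/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{scatter}]
Take $A=1_{[0,T]}(t)\int p^\mu\otimes p^\mu\,F\,d\nu$. The components of $p^\mu$ are collision invariants. So $\operatorname{Div}A$ is supported at $t=0$ and $t=T$, and its mass is at most $CE$. Let $S=S[F(t,x,\cdot)]$. For $0<t<T$, the Cauchy--Binet formula, the Cauchy--Schwarz inequality and Lemma \ref{lower} give
\[
\det A=\frac1{24}\int\det(p_1^\mu,\dots,p_4^\mu)^2\prod_{i=1}^4F(p_i)\,d\nu(p_i)\ge\frac{\cD[F]^2}{24S^4}\gtrsim S^6.
\]
Letting $T\to\infty$ in \eqref{serre}, we get $\int_0^\infty\int S^2\,dxdt\lesssim E^{4/3}$. The extra hypothesis on $\sigma$ gives $\int|Q(F)|\,dp\lesssim S^2$. Hence $Q(F)\in L^1((0,\infty)\times\R^6)$. This proves the convergence in $L^1$, and shows that $G^{[0,\infty)}\in L^1$.

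By Proposition \ref{free} and \eqref{I.S}, it follows that $\int_0^\infty\int\cI(F,F)\,dxdt<\infty$. Now assume \eqref{B}. On $\rth$ we have $C_I\lesssim1$, so \eqref{X.B} holds on intervals of any length. Choose $\varrho$ as in the proof of Proposition \ref{energy}. Split $[0,\infty)$ into finitely many intervals on each of which the middle term of \eqref{X.B} is at most $E$. The same continuity argument gives $N_\lambda([0,\infty))\lesssim\lambda^{-1}$. The proof of \eqref{step} under \eqref{B} is also independent of the length of the interval. Thus $N_\lambda([0,\infty))\lesssim\lambda^{-(m-1)}$, and $G^{[0,\infty)}\in L^1_k$ for $k<m-1$. The convergence in $L^1_k$ follows by dominated convergence.
\end{proof}

\appendix
\section{The dual representation and the pointwise estimates}\label{app}

\subsection{Derivation of the dual representation}
Write
\[
\delta^{(4)}=\delta(p+q-p'-q')\,\delta\big(e(p)+e(q)-e(p')-e(q')\big).
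\]
For fixed $p$ and $q$, polar coordinates in the center of momentum frame give the standard identity
\begin{equation}\label{phase}
\delta^{(4)}\,d\nu(p')d\nu(q')=\frac g{2\sqrt s}\,d\omega
\end{equation}
in both (R) and (N); see \cite{dG}.

\begin{proof}[Proof of Lemma \ref{carleman}]
By \eqref{phase}, the left side of \eqref{carl} equals
\[
\frac2{p^0}\int s\sigma w\,\delta^{(4)}\,d\nu(q)d\nu(p')d\nu(q').
\]
Fix $q'$. By invariance under boosts and rotations, we may compute the integral over $(q,p')$ in the frame where $p=-q'=(0,0,\tilde g/2)$. The delta function forces $q=(z,-\tilde g/2)$ and $p'=(z,\tilde g/2)$ with $z\in\R^2$. It leaves the measure $dz/(q^0\tilde g)$.

In (N) we have $k=\bar g^2=|z|^2$. In (R) we have $k=2p^0(q^0-p^0)$ in this frame, with $2p^0=\sqrt{\tilde s}$ and $|z|\,d|z|=q^0dq^0$. In both cases, integration over the angle of $z$ turns $dz/(q^0\tilde g)$ into $2\pi\,dk/(\tilde g\sqrt{\tilde s})$. This proves \eqref{carl}.
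\end{proof}

\subsection{Proofs of the pointwise estimates}

\begin{proof}[Proof of Lemma \ref{pointwise}]
In (N) the bounds on $g$ follow from the triangle inequality. In (R) the first bound in \eqref{g.e} is immediate, and the second follows from
\[
g^2+2\ge2p^0(q^0-|q|)\ge p^0/q^0.
\]
The third follows from the second and the inequality of \cite{GS},
\[
g^2=2\,\frac{|p-q|^2+|p\times q|^2}{p^0q^0+p\cdot q+1}\ge\frac{|p-q|^2}{p^0q^0}.
\]

In both cases $e(p')=\frac12(e(p)+e(q))+\frac g{2\sqrt s}(p+q)\cdot\omega$. Write $\omega=\omega_0\cos\theta+n\sin\theta$ with $n\perp\omega_0$. Then
\[
e(p')=e(p)\cos^2\tfrac\theta2+e(q)\sin^2\tfrac\theta2+2\zeta(n)\sin\tfrac\theta2\cos\tfrac\theta2,
\]
where $\zeta$ is linear in $n$. This expression is positive for every $\theta$ and both signs of $n$. Hence $\zeta^2\le e(p)e(q)$, which gives \eqref{split}.

The bounds on $\nu\{e\le\Lambda\}$ are direct computations. After a boost to $p=0$, we see that $\nu\{q:g\le a\}\lesssim a^3$ for $a\le1$ in (R), and for all $a$ in (N). In (R) we also have $\sqrt s/g\lesssim1+g^{-1}1_{g\le1}$. So the left side of \eqref{pot} is at most $C(a^2+a^{-1}S[H]+\iota S[H])$ for every $a>0$. Optimizing in $a$ gives \eqref{pot}. Applying \eqref{pot} to each of $G$ and $H$ and taking the smaller bound gives \eqref{I.S}.

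Finally let $\mathcal E=\int eH\,dp$. Splitting at $e=\Lambda$ gives
\[
S[H]\lesssim\Lambda^2+\Lambda^{-2}\mathcal E\ \text{ in (R)},\qquad
S[H]\lesssim\Lambda^{3/2}+\Lambda^{-1}\mathcal E\ \text{ in (N)}.
\]
We optimize in $\Lambda$ and use $S[H]\le\mathcal E$. This gives $S[H]^{5/3}+\iota S[H]^2\lesssim\mathcal E$, and \eqref{I.e} follows from \eqref{I.S}.
\end{proof}

\end{document}
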